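\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\I}{\mathbb I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\hf}{\hat f}

\title{Minimax thresholding on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the estimation of a function on the vertices of a weighted graph, under a bound on its total variation. Matching upper and lower bounds have been available only for special graphs, such as paths, grids and trees of bounded degree. We determine the minimax risk, up to a logarithmic factor, for every graph, every radius and every design. It is given by the number of cells in an isoperimetric partition of the graph. It is attained in polynomial time, with exponential confidence, by sorting the observations along suitable orderings of the vertices and thresholding their Haar coefficients. The estimator knows neither the radius nor the design distribution.

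A second construction solves the same problem, in fixed design, for the classes with gradient in $\ell_p$, $1\le p\le2$. Finally, we show that total variation denoising itself is minimax up to a logarithmic factor on every graph, even when the function is observed through an arbitrary linear operator.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected graph, with a set $\X$ of $N\ge2$ vertices, a set $E$ of edges, and positive weights $(w_e)_{e\in E}$. We wish to recover a function $f:\X\to\R$ from $n\ge 2$ noisy values. For an edge $e=\{x,y\}$, write $|\nabla_ef|=|f(x)-f(y)|$. The regularity of $f$ is described by the classes
$$\Theta_p(V)=\{f:\ \cE_p(f)\le V^p\},\qquad \cE_p(f)=\sum_{e\in E}w_e|\nabla_ef|^p,\qquad V>0 .$$
The main case is the total variation $\TV=\cE_1$, which allows $f$ to jump across small cuts. We write $w(\partial U)$ for the total weight of the edges leaving a set $U\subset\X$.

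The observations $(X_i,Y_i)_{i\le n}$ follow one of two models.
\begin{itemize}
\item[(F)] \emph{Fixed design.} The $X_i$ are arbitrary vertices and $Y_i=f(X_i)+\xi_i$, with independent standard Gaussian $\xi_i$. We put $m(x)=\#\{i:X_i=x\}$.
\item[(R)] \emph{Random design.} The pairs are i.i.d., $|Y_i|\le1$, $X_i$ has an arbitrary law $\rho_X$, and $f(x)=\E[Y_i|X_i=x]$, so that $|f|\le 1$. We put $m=n\rho_X$.
\end{itemize}
In both models the loss is $\|g\|_m^2=\sum_xm(x)g(x)^2$, and the minimax risk is
$$\cR(\Theta)=\inf_{\hf}\ \sup_{f\in\Theta}\ \E\|\hf-f\|_m^2 .$$
Here $G$ and $m$ are fixed, and the infimum includes the estimators that know $m$. In (R) the supremum also runs over the conditional laws of $Y_i$. Other noise levels reduce to these by scaling.

The risk over $\Theta_1(V)$ has been computed for several families of unweighted graphs, with $m\equiv1$. In the main range of $V$, it has order $V^{2/3}n^{1/3}$ on the path \cite{MG,DJ98}. It has order $V$, up to logarithms, on grids of dimension at least two \cite{HR,SWT}. In \cite{PSST} it is proved that the path is the hardest connected graph, and that trees of bounded degree are as hard as the path. Nearest neighbour graphs of regular designs are treated in \cite{PSCW}, and functions with few jumps in \cite{FG}.

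For a general graph, the known upper bounds involve the pseudo-inverse or the spectrum of the incidence matrix \cite{WSST,HR}, while the lower bound of \cite{SWT} involves the maximal degree. These need not match. The minimax risk of a convex set can be expressed through its local entropy \cite{Ney}, but this leaves the entropy to be computed and gives no efficient estimator. To our knowledge, three questions have thus remained open. What is the order of $\cR(\Theta_1(V))$ on an arbitrary graph? Can it be reached in polynomial time, without knowing $V$? Is total variation denoising \cite{ROF} optimal on every graph?

We answer these questions up to logarithmic factors. Our starting point is the idea used by Kerkyacharian and Picard \cite{KP} for regression on the line: replace the design points by their ranks, and threshold the wavelet coefficients of the sorted responses. The unknown design then disappears from the algorithm. A graph has no natural order, so the problem becomes that of finding good ones. Depth-first orders of spanning trees were used in \cite{PSST}, and Haar bases of trees in \cite{GNC,SKS}. We show that some orders preserve the minimax risk of the graph itself. For these orders, whenever a function needs many steps to be approximated, one can build from it a family of equally many alternatives that no estimator can tell apart.

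Section 2 describes the estimator. Section 3 deals with total variation, in both models. Section 4 deals with $\Theta_p(V)$ for $1\le p\le 2$; for $p\ge2$, linear estimators are already known to be nearly optimal \cite{JN}. Section 5 is devoted to least squares. We do not determine the exact logarithmic factors, and on paths and grids the results quoted above remain more precise.

Throughout, $L=\lceil\log_2(nN)\rceil$. The letters $C,D,\gamma$ denote positive absolute constants, which may change between occurrences. Running times count operations on real numbers.

\section{Orderings and thresholding procedures}

An \emph{ordering} is a total order on $\X$. A \emph{jump} of a function is a pair of consecutive vertices at which it takes different values. A \emph{library} is a list of $R$ orderings. In (R), it must not depend on the sample.

The Haar basis of $\R^n$ is obtained by halving $\{1,\dots,n\}$ recursively, as evenly as possible. It consists of the constant unit vector and, for each interval that is split, of a unit vector with zero sum, supported on that interval and constant on each half. A sequence with $J$ jumps has at most $1+JL$ nonzero coefficients.

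\subsection{Estimation algorithm}
Put $\Lambda^2=32\log(nNR)$.
\begin{itemize}
\item Step 1: Sorting. For each ordering $r$, sort the observations by the position of $X_i$, breaking ties by index. Compute the Haar coefficients $(\hat\beta^r_k)_{k\le n}$ of the sorted responses.
\item Step 2: Thresholding. Select an ordering $\hat r$ minimizing $\sum_k\min\{(\hat\beta^r_k)^2,\Lambda^2\}$. Keep its coefficients of modulus larger than $\Lambda$, and call $\hat s$ their number.
\item Step 3: Reconstruction. Invert the transform and undo the sorting, to get $\hat\theta\in\R^n$. At an observed vertex $x$, let $\hf(x)$ be the mean of the $\hat\theta_i$ with $X_i=x$. At any other vertex, copy the value of the last observed vertex before it in the ordering $\hat r$, or of the first observed vertex if there is none. In (R), clip $\hf$ to $[-1,1]$.
\end{itemize}
For $R=1$ this is essentially the algorithm of \cite{KP}, with the Haar wavelet. The selection rule comes from \cite{DJlib}. The next two statements are standard in nature (see \cite{DJlib,BM} for the first), and we prove them in the form needed.

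\subsection{Two elementary bounds}

\begin{proposition}\label{oracle}
Let $g$ be a fixed function having at most $J$ jumps for some ordering of the library, with $|g|\le1$ in {\rm (R)}. For every $t>0$, with probability at least $1-3e^{-t}$,
$$\|\hf-f\|_m^2\le C\big(\|f-g\|_m^2+(J+1)L\Lambda^2+t\big).$$
\end{proposition}

\begin{proof}
We first condition on the design. Let $\theta=(f(X_i))_i$, $\bar g=(g(X_i))_i$ and $\xi=Y-\theta$, and let $|\cdot|$ be the Euclidean norm. In both models $\E e^{\langle u,\xi\rangle}\le e^{|u|^2/2}$ for all $u$. If $P$ is an orthogonal projection of rank $s$ and $\zeta$ is an independent standard Gaussian vector, it follows that
$$\E e^{|P\xi|^2/4}=\E e^{\langle P\zeta,\xi\rangle/\sqrt2}\le\E e^{|P\zeta|^2/4}=2^{s/2}.$$
The library provides at most $nR$ Haar vectors. For a set $\mathcal S$ of them, let $P_{\mathcal S}$ be the projection on their span, and put $Z=\max_{\mathcal S}\big(|P_{\mathcal S}\xi|^2-\Lambda^2|\mathcal S|/8\big)$. Then
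$$\E e^{Z/4}\le\sum_{\mathcal S}\Big(\frac{\sqrt2}{nNR}\Big)^{|\mathcal S|}\le e,\qquad\text{so}\qquad \P(Z>4+4t)\le e^{-t}.$$

The vector $\hat\theta$ minimizes $|Y-u|^2$ plus $\Lambda^2$ times the number of nonzero coefficients of $u$, over all $u$ and all the bases. In one of the bases, $\bar g$ has $s\le1+JL$ nonzero coefficients. Hence
$$|\hat\theta-\theta|^2+\Lambda^2\hat s\le|\bar g-\theta|^2+\Lambda^2s+2\langle\xi,\hat\theta-\bar g\rangle .$$
The last term is at most $4Z+\frac12\Lambda^2(s+\hat s)+\frac14|\hat\theta-\bar g|^2$. This gives
\begin{equation}\label{emp}
|\hat\theta-\theta|^2+\Lambda^2\hat s\le3|\bar g-\theta|^2+3\Lambda^2s+8Z .
\end{equation}
Write $\|h\|_{\hat m}^2=\sum_ih(X_i)^2$. Averaging and clipping ensure that $\|\hf-f\|_{\hat m}\le|\hat\theta-\theta|$, which settles (F).

In (R), let $h$ be a fixed function with $|h|\le2$. For $0\le z\le 1$ we have $e^z\le1+2z$ and $e^{-z}\le1-z/2$. Taking $z=h(X_i)^2/4$ yields
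\begin{equation}\label{chern}
\E\exp\big(\tfrac14\|h\|_{\hat m}^2-\tfrac12\|h\|_m^2\big)\le1,\qquad
\E\exp\big(\tfrac18\|h\|_m^2-\tfrac14\|h\|_{\hat m}^2\big)\le1 .
\end{equation}
By the first inequality, $|\bar g-\theta|^2\le2\|f-g\|_m^2+4t$ with probability at least $1-e^{-t}$.

Next, there are at most $RN^j(2n+1)^{j+1}$ functions $u$ with values in $[-1,1]\cap n^{-1}\mathbb Z$ and with $j$ jumps for some ordering. By the second inequality and a union bound, with probability at least $1-e^{-t}$, all of them satisfy, for all $j$,
$$\|u-f\|_m^2\le2\|u-f\|_{\hat m}^2+C\Lambda^2(j+1)+8t .$$
The sorted sequence $\hat\theta$ has at most $3\hat s$ jumps, so $\hf$ has at most $6\hat s$. Rounding $\hf$ to the grid creates no jump, and moves it by at most $1$ in both norms. We apply the last bound to the rounded function and conclude with \eqref{emp}.
\end{proof}

\begin{lemma}\label{low}
Let $\phi_1,\dots,\phi_k$ have disjoint supports and $\|\phi_j\|_m\le1$, with $|\phi_j|\le1$ in {\rm (R)}. If $\Theta$ contains all the functions $\frac12\sum_j\pm\phi_j$, then $\cR(\Theta)\ge\frac1{30}\sum_j\|\phi_j\|_m^2$.
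\end{lemma}

\begin{proof}
This is Assouad's argument. Draw the signs uniformly, and in (R) take $Y_i\in\{-1,1\}$. The Kullback divergence between two laws differing only in the $j$-th sign is at most $\|\phi_j\|_m^2\le1$. In (R) this follows from $a\log\frac{1+a}{1-a}\le4a^2$ for $|a|\le\frac12$. By Pinsker's inequality, the sign of $\sum_xm(x)\hf(x)\phi_j(x)$ is wrong with probability at least $(1-2^{-1/2})/2$. When it is wrong, the loss on the support of $\phi_j$ is at least $\|\phi_j\|_m^2/4$.
\end{proof}

\section{Total variation situation}

\subsection{Complexity of the graph and estimation rule}

\subsubsection{The critical quantity}
We define
\begin{equation}\label{kappa}
\kappa(V)=\max\Big\{\sum_j\big(1\wedge m(U_j)\big):\ \sum_j\frac{w(\partial U_j)}{\sqrt{1\vee m(U_j)}}\le V\Big\},
\end{equation}
the maximum being taken over all partitions $(U_j)$ of $\X$. The trivial partition shows that $\kappa(V)\ge1$. When $m\equiv1$, $\kappa(V)$ is the largest number of cells in a partition with $\sum_jw(\partial U_j)/\sqrt{|U_j|}\le V$.

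\subsubsection{The library}
A \emph{decomposition tree} is a rooted tree $T$ whose leaves are the vertices of $G$. It comes with a map $\iota$ from its nodes to $\X$, equal to the identity on the leaves. Each edge $e=\{x,y\}$ of $T$ also comes with a path $P_e$ of $G$ joining $\iota(x)$ to $\iota(y)$. Let $\X_e$ be the set of leaves below $e$, and put $c_e=w(\partial\X_e)$.

We use the following theorem of R\"acke \cite{Ra}, which was proved for routing in networks. \emph{One can compute in polynomial time decomposition trees $T_1,\dots,T_R$ and a probability vector $(q_r)$ such that, for every edge $a$ of $G$,}
\begin{equation}\label{racke}
\sum_rq_r\sum_{e\in T_r:\ a\in P_e}c_e\le\alpha\,w_a,\qquad\alpha\le C\log N .
\end{equation}
By Carath\'eodory's theorem we may assume $R\le|E|+1\le N^2$.

Extend $f$ to the nodes of $T$ as $f\circ\iota$, and put $\TV_T(f)=\sum_{e\in T}c_e|\nabla_ef|$. The triangle inequality along the paths $P_e$ and \eqref{racke} give, for every $f$,
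\begin{equation}\label{best}
\min_r\TV_{T_r}(f)\le\alpha\,\TV(f).
\end{equation}
The paths will play no further role. We may assume that each internal node has exactly two children. Indeed, suppressing a node with one child does not increase $\TV_T$. Replacing a node with many children by a binary tree of nodes with the same image under $\iota$ leaves $\TV_T$ unchanged. All the $c_e$ are then positive.

Our library consists of the left-to-right orderings of the leaves of $T_1,\dots,T_R$. It depends on $G$ only.

\begin{theorem}\label{tv}
In both models, for every graph $G$, every design and every $V>0$, we have $\cR(\Theta_1(V))\ge\kappa(V)/30$, and the thresholding estimator satisfies
$$\sup_{f\in\Theta_1(V)}\P\big\{\|\hf-f\|_m>\eta\big\}\le3e^{-\gamma\eta^2}\qquad\text{for all }\eta\ge DL\sqrt{\kappa(V)} .$$
In particular,
$$\frac{\kappa(V)}{30}\le\cR(\Theta_1(V))\le\sup_{f\in\Theta_1(V)}\E\|\hf-f\|_m^2\le CL^2\kappa(V).$$
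\end{theorem}

\begin{rem}
The estimator uses neither $V$ nor $\rho_X$, and it competes with estimators that know both. The comparison holds for each graph and each design separately.

Upper bounds on $\kappa$ follow from isoperimetric inequalities. Suppose that $m\equiv1$ and $w(\partial U)\ge|U|^\nu$ whenever $|U|\le n/2$, with $0\le\nu\le1/2$. All the cells but one have this size, so convexity gives
$$\kappa(V)\le1+\big(Vn^{1/2-\nu}\big)^{2/(3-2\nu)} .$$
The values $\nu=0$ and $\nu=1/2$ give back the rates of the path and of the planar grid.

Some logarithm is necessary in the comparison of $\cR$ with $\kappa$. On the unweighted star, $\kappa(V)\le1+V$. But $\Theta_1(V)$ contains an $\ell_1$ ball, whose risk has order $V\sqrt{\log n}$ for $V=\sqrt n$ \cite{DJlp}.
\end{rem}

\subsection{Proof of the theorem}

For the lower bound, apply Lemma \ref{low} to $\phi_j=\I_{U_j}/\sqrt{1\vee m(U_j)}$, where $(U_j)$ is optimal in \eqref{kappa}. The upper bound rests on the following lemma.

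\begin{lemma}\label{tree}
Let $T$ be one of the trees, let $W=\TV_T(f)$ and let $\lambda\ge8$. Assume that $m$ takes integer values or that $|f|\le1$. There exist an integer
$$k\le2\kappa(V)\Big(1+\frac{12W}{\lambda V}\Big)$$
and a function $g$ with at most $3k$ jumps for the ordering of $T$, such that $\|g\|_\infty\le\|f\|_\infty$ and $\|f-g\|_m^2\le(2k+1)\lambda^2$.
\end{lemma}

Given $f\in\Theta_1(V)$, take the best tree in \eqref{best} and $\lambda=8L$. Then $k\le C\kappa(V)$. Since $\Lambda^2\le CL$, Proposition \ref{oracle} shows that $\|\hf-f\|_m^2\le C(L^2\kappa(V)+t)$ with probability at least $1-3e^{-t}$. This is the theorem. It remains to prove the lemma.

\subsubsection{Construction of $g$}
We use a stopping rule in the spirit of \cite{BS}. Give mass zero to the internal nodes. For a set $B$ of nodes, put
$$\Var(B)=\min_{a\in\R}\sum_{x\in B}m(x)(f(x)-a)^2 .$$
Visit the nodes, children before parents. At a node $x$, let $B_x$ be the union of $\{x\}$ and of those sets $B_y$, $y$ a child of $x$, which have not been detached. If $\Var(B_x)>\lambda^2$, detach $B_x$ and call it a \emph{block} with top $x$. The blocks are disjoint and connected, and their tops are internal nodes. Let $k$ be their number.

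Deleting the $k$ tops cuts $T$ into at most $2k+1$ components. Each of them is an undetached set $B_y$, so its variance is at most $\lambda^2$. Let $g$ be the $m$-mean of $f$ on each component, or $0$ if the component has no mass. Then $\|f-g\|_m^2\le(2k+1)\lambda^2$.

If two consecutive leaves lie in different components, exactly one of them lies below some child of a top. The leaves below the two children of a top form two adjacent intervals. So each top creates at most three jumps. We now have to bound $k$, and we may assume $k\ge1$.

\subsubsection{Study of one block}
Let $B$ be a block, and let $v>0$ be the sum of $c_e|\nabla_ef|$ over its edges. Choose a node $o\in B$ such that every component of $B\setminus\{o\}$ has mass at most $m(B)/2$. Each edge $e$ of $B$ splits $B$ in two. Let $S_e$ be the side not containing $o$, so that $m(S_e)\le m(B\setminus S_e)$.

We claim that there is a set $F_B$ of edges of $B$ with the following properties.
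\begin{enumerate}
\item[(i)] $\sum_{e\in F_B}c_e/\sqrt{1\vee m(S_e)}\le6v/\lambda$.
\item[(ii)] Removing $F_B$ splits $B$ into parts $B'$ with $\sum_{B'}(1\wedge m(B'))\ge2$.
\item[(iii)] Both parts $B'$ adjacent to an edge $e\in F_B$ satisfy $1\vee m(B')\ge1\vee m(S_e)$.
\end{enumerate}
On $B$ we have $f-f(o)=\sum_ea_e\I_{S_e}$, with $\sum_ec_e|a_e|=v$. Call $e$ \emph{heavy} if $m(S_e)\ge1$, and \emph{light} otherwise. Split the sum accordingly as $f_1+f_2$. Since $\Var(B)>\lambda^2$, one of $\|f_1\|_m$ and $\|f_2\|_m$ exceeds $\lambda/2$.

Suppose first that $\|f_1\|_m>\lambda/2$. As $\|f_1\|_m\le\sum_{e\ \rm heavy}|a_e|\sqrt{m(S_e)}$, some heavy edge satisfies $c_e/\sqrt{m(S_e)}\le2v/\lambda$. Then $F_B=\{e\}$ has the three properties.

Suppose now that $\|f_2\|_m>\lambda/2$. This is impossible for integer masses, so $|f|\le1$. Along a path starting from $o$, the light edges come last. Thus $f_2(x)$ is a difference of two values of $f$, and $|f_2|\le2$. Call a light edge \emph{cheap} if $c_e\le16\,v\,m(S_e)/\lambda^2$, and let $S$ be the union of the sets $S_e$ over the cheap edges. Outside $S$, only the other light edges contribute to $f_2$, so
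$$\sum_{x\in B\setminus S}m(x)|f_2(x)|\le\frac{\lambda^2}{16v}\sum_ec_e|a_e|=\frac{\lambda^2}{16}.$$
Hence $\lambda^2/4<4m(S)+\lambda^2/8$, and $m(S)>\lambda^2/32\ge2$. The maximal cheap sets $S_e$ are disjoint, cover $S$, and have mass less than $1$. We select some of them, with total mass in $[2,3)$, and let $F_B$ be the set of their edges. Then $\sum_{F_B}c_e\le48v/\lambda^2\le6v/\lambda$, which is (i). The selected sets are among the parts, which gives (ii). Property (iii) holds because the edges are light.

\subsubsection{Study of the number of blocks}
Put $r=\lfloor k\min\{1,\lambda V/(12W)\}\rfloor$. Take the $r$ blocks with the smallest values of $v$. These values add up to at most $rW/k$. Remove from $T$ the corresponding sets $F_B$. The nonempty leaf sets of the resulting components form a partition $(U_j)$ of $\X$.

Consider an edge of $G$ leaving $U_j$. The path of $T$ between its endpoints leaves the component of $U_j$ through a removed edge $e$, so this edge of $G$ is counted in $c_e$. Therefore $w(\partial U_j)$ is at most the sum of the $c_e$ over the removed edges adjacent to that component. Each removed edge is adjacent to two components, so (i) and (iii) give
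$$\sum_j\frac{w(\partial U_j)}{\sqrt{1\vee m(U_j)}}\le2\cdot\frac6\lambda\cdot\frac{rW}k\le V .$$

In each selected block, discard the part containing the top. By (ii), the remaining parts satisfy $\sum(1\wedge m(B'))\ge1$. The highest node of such a part lies just below a removed edge, so it is the highest node of its component. All these parts therefore lie in distinct components, and $\sum_j(1\wedge m(U_j))\ge r$.

We conclude that $r\le\kappa(V)$. Thus $k\min\{1,\lambda V/(12W)\}\le r+1\le2\kappa(V)$, which proves the lemma and the theorem. \qed

\section{Sobolev situation}

\subsection{Assumptions and result}

In this section the design is fixed and $1\le p\le2$. For $p>1$, indicator functions can be too costly to serve as alternatives, and we replace them by general bumps. Let $\kappa_p(V)$ be the largest number of functions $\phi_j$ with disjoint supports such that
$$\|\phi_j\|_m=1\quad\text{for all }j,\qquad\sum_j\cE_p(\phi_j)\le V^p .$$
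A constant function shows that $\kappa_p(V)\ge1$.

\begin{theorem}\label{sob}
In model {\rm (F)}, for every graph, every design, every $1\le p\le2$ and every $V>0$, we have $\cR(\Theta_p(V))\ge\kappa_p(V)/30$. From $(G,m,p,V)$ one can compute in polynomial time a library for which
$$\sup_{f\in\Theta_p(V)}\P\big\{\|\hf-f\|_m>\eta\big\}\le3e^{-\gamma\eta^2}\qquad\text{for all }\eta\ge DL^3\sqrt{\kappa_p(V)} .$$
In particular, the risk of $\hf$ over $\Theta_p(V)$ is at most $CL^6\,\cR(\Theta_p(V))$.
\end{theorem}

\begin{rem}
The library now depends on $(p,V)$. However, libraries for polynomially many pairs $(p,V)$ can be merged, and by Proposition \ref{oracle} the resulting estimator satisfies all the corresponding bounds at once.

For $p=2$, the link between small Laplacian eigenvalues and disjointly supported functions is a theorem of \cite{LOT}. Our proof uses no spectral theory. It combines ball growing \cite{Aw} with a game between trees and edge lengths, a scheme that goes back to \cite{AKPW} and is used for routing in \cite{Ra,ER}. What is new is that the payoff is bounded by the statistical quantity $\kappa_p(V)$.
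\end{rem}

\subsection{Proof of the theorem}

Write $\kappa=\kappa_p(V)$. An edge meets at most two of the supports, so
$$\cE_p\Big(\frac12\sum_j\pm\phi_j\Big)\le\frac12\sum_j\cE_p(\phi_j).$$
Lemma \ref{low} gives the lower bound. For the upper bound we shall use $\kappa$ through the following observation.

\begin{lemma}\label{pack}
If the $\phi_j$ have disjoint supports, norms $t_j=\|\phi_j\|_m>0$, and $\sum_j\cE_p(\phi_j)\le2V^p$, then $\sum_j(1\wedge t_j^p)\le5\kappa$.
\end{lemma}

\begin{proof}
Number the functions so that $\cE_p(\phi_j)/t_j^p$ is nondecreasing. If there are more than $\kappa$ of them, the first $\kappa+1$ ratios add up to more than $V^p$, by the definition of $\kappa$. So every ratio of index $j>\kappa$ exceeds $V^p/(\kappa+1)$. It follows that $\sum_{j>\kappa}t_j^p\le2(\kappa+1)\le4\kappa$.
\end{proof}

\subsubsection{Study of one metric}
Let $y$ be a probability vector on $E$, with $y_e\ge1/(2|E|)$ for all $e$. Give the edge $e$ the length $\ell_e=V(y_e/w_e)^{1/p}$, so that $\sum_ew_e\ell_e^p=V^p$. Let $d$ be the shortest path distance. Put $\delta_1=1/(nL)$ and $\delta_{s+1}=8L\delta_s$. Let $s^*$ be the first index with $\delta_{s^*}\ge1$, so that $s^*\le2L$.

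We build nested partitions of the observed vertices into \emph{clusters}, at levels $0,\dots,s^*$. Each cluster $Q$ has a centre $z_Q$. At level $0$, the clusters are the single observed vertices, which are their own centres.

To form level $s$, repeat the following until all the clusters of level $s-1$ have been used. Pick the centre $z$ of an unused one. Let $B_i$ be the union of the unused clusters whose centres are within distance $i\delta_s$ of $z$. Take the first $i\ge0$ such that $m(B_{i+1})\le2m(B_i)$. Since masses lie between $1$ and $n$, we have $i+1\le L$. The set $B_{i+1}$ becomes a cluster of level $s$, with centre $z$. Its \emph{core} is the set of the centres of the clusters forming $B_i$.

By construction, distinct cores of level $s$ are more than $\delta_s$ apart. By induction, every vertex of a cluster of level $s-1$ is within distance $2L\delta_{s-1}=\delta_s/4$ of its centre (this distance is $0$ for $s=1$). For $Q$ of level $s\ge1$, put
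$$\phi_Q=\big(\delta_s/2-d(\cdot,\text{core of }Q)\big)_+,\qquad t_Q=\|\phi_Q\|_m .$$
At a given level these functions have disjoint supports and satisfy $|\nabla_e\phi_Q|\le\ell_e$. So their energies add up to at most $2V^p$, and Lemma \ref{pack} applies. Moreover $\phi_Q\ge\delta_s/4$ on $B_i$, which carries at least half the mass of $Q$. Hence
\begin{equation}\label{bump}
t_Q^2\ge\delta_s^2\,m(Q)/32 .
\end{equation}

For $Q$ of level $s<s^*$, let $Q'$ be its parent. Put
$$d_Q=d(z_Q,z_{Q'})\le L\delta_{s+1},\qquad\lambda=46L^2,\qquad b_Q=\sqrt{m(Q)}\,d_Q/\lambda .$$
If $s\ge1$, then \eqref{bump} gives $b_Q\le t_Q$. At level $0$ we have $d_Q\le1/n$, so the $b_Q$ add up to at most $1$. At level $s^*$ we have $t_Q\ge1/6$, so Lemma \ref{pack} shows that there are at most $180\kappa$ clusters.

Call a cluster \emph{free} if it has level $s^*$ or if $b_Q\ge1$. Summing Lemma \ref{pack} over the levels, we get
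\begin{equation}\label{payoff}
\#\{\text{free clusters}\}+\sum_{Q\text{ not free}}b_Q^p\le K:=101\,L\kappa .
\end{equation}

For each $Q$ which is not free, fix a shortest path $P_Q$ from $z_Q$ to $z_{Q'}$, empty if $d_Q=0$. Define
$$u_e=\frac1{y_e}\sum_{Q:\ e\in P_Q}b_Q^p\,\frac{\ell_e}{d_Q}.$$
Then $\sum_eu_ey_e=\sum_{Q\text{ not free}}b_Q^p$. This sum is at most $K$. It is also at most the number of its terms, hence at most $2Ln$. In particular $u_e\le H:=4|E|Ln$.

Now let $f\in\Theta_p(V)$. Put $a_Q=f(z_Q)-f(z_{Q'})$ and $y^f_e=w_e|\nabla_ef|^p/V^p$, so that $\sum_ey^f_e\le1$ and $|\nabla_ef|^p=\ell_e^p\,y^f_e/y_e$. H\"older's inequality along $P_Q$ gives
$$|a_Q|^p\le d_Q^{p-1}\sum_{e\in P_Q}\ell_e^{1-p}|\nabla_ef|^p=d_Q^p\sum_{e\in P_Q}\frac{\ell_e}{d_Q}\,\frac{y^f_e}{y_e}.$$
Therefore
\begin{equation}\label{lin}
\sum_{Q\text{ not free}}\Big(\frac{\sqrt{m(Q)}\,|a_Q|}{\lambda}\Big)^p\le\sum_eu_e\,y^f_e .
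\end{equation}
The point is that the right-hand side is linear in $y^f$.

\subsubsection{Construction of the library}
We use multiplicative weights \cite{FS}. Let $R=\lceil H\log(2|E|)\rceil$. For $r=1,\dots,R$, let $q^r$ be the probability vector on $E$ proportional to $\prod_{r'<r}(1+u_e^{r'}/H)$. Carry out the construction above with
$$y_e=\frac12\Big(q^r_e+\frac1{|E|}\Big),$$
and call $u^r$ the resulting vector. The $r$-th ordering is any one in which all the clusters are intervals. None of these steps requires the value of $\kappa$.

We have $\sum_eq^r_eu^r_e\le2K$. So the sum over $e$ of the products above, which starts at $|E|$, is multiplied by at most $e^{2K/H}$ in each round. Since $1+z\ge2^z$ on $[0,1]$, every edge satisfies
$$\frac{\log2}H\sum_{r\le R}u^r_e\le\log|E|+\frac{2KR}H,\qquad\text{hence}\qquad\frac1R\sum_{r\le R}u_e^r\le5K .$$
Consequently, for every $f\in\Theta_p(V)$, there is a round in which the right-hand side of \eqref{lin} is at most $5K$.

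\subsubsection{Study of the approximation error}
Fix $f$ and such a round. On the observed vertices,
$$f=\sum_{Q\text{ of level }s^*}f(z_Q)\,\I_Q+\sum_{Q\text{ of level }<s^*}a_Q\,\I_Q .$$
Let $g$ be obtained by keeping the free clusters and those with $\sqrt{m(Q)}\,|a_Q|>\lambda$. By \eqref{payoff} and \eqref{lin}, at most $6K$ terms are kept, so $g$ has at most $12K$ jumps.

The clusters of one level are disjoint, and $z^2\le z^p$ on $[0,1]$. Hence
$$\|f-g\|_m^2\le s^*\sum_{Q\text{ not kept}}m(Q)a_Q^2\le2L\cdot5K\lambda^2\le CL^6\kappa .$$
As $\Lambda^2\le CL$, Proposition \ref{oracle} completes the proof. \qed

\section{Least squares results}

\subsection{Model and result}

We come back to total variation. Let $A$ be any linear map from $\R^{\X}$ to $\R^n$, and suppose that we observe $Y=Af+\xi$, where $\xi$ is a standard Gaussian vector. Let $\tilde f$ minimize $|Y-Ag|$ over $g\in\Theta_1(V)$. When $Af=(f(X_i))_i$, this is the constrained form of total variation denoising. Put
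$$\cR_A(V)=\inf_{\hat\theta}\ \sup_{f\in\Theta_1(V)}\E|\hat\theta-Af|^2 .$$

\begin{theorem}\label{ls}
For every graph, every linear map $A$ and every $V>0$,
$$\sup_{f\in\Theta_1(V)}\E|A\tilde f-Af|^2\le C(\log N)^{3/2}\big(1+\cR_A(V)\big).$$
\end{theorem}

\begin{rem}
If $A$ does not annihilate the constants, then $\cR_A(V)\ge1$ and the additive term can be dropped.

Let $\Delta$ be the Laplacian of $G$. Take for $A$ the operator equal to $\Delta^{-j}$ on the functions of zero sum, and to the identity on the constants. The theorem then shows that graph trend filtering \cite{WSST} with the constraint $\TV(\Delta^j\theta)\le V$ is nearly minimax on every graph.

Zhang \cite{Zh} obtained nearly minimax estimators for convex hulls of few points, by means of Kolmogorov widths. The projection argument below also appears in \cite{DHL}. The set $\Theta_1(V)$ may have exponentially many extreme points modulo constants, and it is \eqref{best} that brings it within reach of these arguments.
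\end{rem}

\subsection{Proof of the theorem}

Consider the functions $\I_{\X_e}/c_e$, where $e$ runs over the edges of the trees of Section 3. There are at most $2N^3$ of them, and each has total variation $1$. Summing increments from the root of the best tree in \eqref{best}, we see that every function $h$ is a constant plus a combination of them with coefficients of $\ell_1$ norm at most $\alpha\TV(h)$.

Let $F_0$ be the image of the constants under $A$. Let $\mathcal A$ be the set of the projections on $F_0^\perp$ of the vectors $A\I_{\X_e}/c_e$. Define
$$d_k=\min_{F\subset F_0^\perp,\ \dim F\le k}\ \max_{a\in\mathcal A}\ \mathrm{dist}(a,F),$$
where $F$ denotes a linear subspace. Let $k\ge0$ be the smallest integer such that $Vd_k\le k+1$.

\subsubsection{Upper bound}
Let $F$ attain $d_k$, and let $P$ be the projection on $F_0\oplus F$. Put $h=\tilde f-f$, so that $\TV(h)\le2V$. Since $A\tilde f$ is the projection of $Y$ on a closed convex set containing $Af$,
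$$|Ah|^2\le\langle\xi,Ah\rangle\le|P\xi|\,|Ah|+2\alpha V\max_{a\in\mathcal A}|\langle\xi,a-Pa\rangle| .$$
It follows that
$$\E|Ah|^2\le k+1+4\alpha Vd_k\sqrt{2\log(4N^3)}\le C(k+1)(\log N)^{3/2}.$$

\subsubsection{Lower bound}
Assume $k\ge1$, so that $d_{k-1}>k/V$. Choose $k$ elements of $\mathcal A$ spanning a parallelepiped of maximal volume, and let $B$ be the matrix having them as columns. Each column is at distance at least $d_{k-1}$ from the span of the others, since otherwise an exchange would increase the volume. The diagonal entries of $(B^tB)^{-1}$ are the inverse squares of these distances. So the singular values $s_j$ of $B$ satisfy
$$\frac1k\sum_{j\le k}s_j^{-2}\le\frac{V^2}{k^2}.$$

For $t\in[-V/k,V/k]^k$, the vector $Bt$ equals $Af$ for some $f\in\Theta_1(V)$. Give the coordinates of $t$ independent densities proportional to $\cos^2(\pi kt_j/(2V))$. The Fisher information of each is $\pi^2k^2/V^2$. The van Trees inequality \cite{GL} states that the error matrix of any estimator $\hat t$ dominates the inverse of the total information:
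$$\E(\hat t-t)(\hat t-t)^t\succeq\big(B^tB+\pi^2k^2V^{-2}\,\mathrm{Id}\big)^{-1}.$$
Projecting an estimator of $Bt$ on the range of $B$ can only reduce its loss. Hence, by convexity,
$$\cR_A(V)\ge\sum_{j\le k}\Big(1+\frac{\pi^2k^2}{V^2s_j^2}\Big)^{-1}\ge\frac k{1+\pi^2}.$$
Together with the upper bound, this proves the theorem. \qed

\end{document}
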